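# Global stability of the Oseen vortex at every Reynolds number: three-dimensional flows and exterior domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Oseen vortex of any circulation attracts all finite-energy perturbations, of any size, under the three-dimensional Navier–Stokes equations with periodicity along the axis. The result holds for every Leray solution, without symmetry or localization, and in the presence of an arbitrary compact no-slip obstacle. We characterize the data that converge at a given algebraic rate. This removes the smallness of the perturbation from the theorem of Li, Zhang and Zhang on the vortex filament. It also removes the smallness of the circulation from the theorem of Gallay and Maekawa on exterior domains, and from the small-obstacle limit of Iftimie, Lopes Filho and Nussenzveig Lopes.

## 1. Introduction

### 1.1. Previous results

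We consider the Navier–Stokes equations with unit viscosity. For $x\in\mathbb R^2$ put
$$G_t(x)=\frac1{4\pi t}e^{-|x|^2/4t},\qquad \Theta_t(x)=\frac{x^\perp}{2\pi|x|^2}\big(1-e^{-|x|^2/4t}\big).$$
The Oseen vortex is the solution $\alpha\Theta_t$, and its circulation $\alpha$ is the Reynolds number. Gallay and Wayne [GW] proved that these vortices attract all flows in the whole plane with integrable vorticity. Their proof rests on the scalar transport–diffusion equation for the vorticity. It does not survive vortex stretching or the creation of vorticity at a wall.

**Three dimensions, periodic along the axis.** Bedrossian, Germain and Harrop-Griffiths [BGH] developed the linear and perturbative theory for all $\alpha$. Li, Zhang and Zhang [LZZ] proved, for large $\alpha$, that the non-axisymmetric part of a perturbation decays at the rate $t^{-\kappa\sqrt\alpha}$ in self-similar variables. Their perturbations are Gaussian-localized and smaller than an unspecified $\varepsilon(\alpha)$. Large perturbations have been treated under fast background rotation [GR], and by Vila [V] under helical symmetry, where the vertical mean is radial.

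**Planar exterior domains.** Convergence to the Oseen vortex was proved for small $\alpha$ by Iftimie, Karch and Lacave [IKL] and by Gallay and Maekawa [GM]. The explicit range in [GM] is $|\alpha|<4.956$. For large $\alpha$, the energy of the perturbation was known to be $O(\log t)$, and even boundedness of the solution in $L^{2,\infty}$ was open [GM, Ga]. The limit of a vanishing obstacle was likewise identified only for small circulation [ILL]. For finite-energy perturbations in the whole plane, see also [BN] and the remarks after Theorem 1.1 in [V].

### 1.2. Setting

Let $X=\mathbb R^2\times\mathbb T$, where $\mathbb T=\mathbb R/\ell\mathbb Z$ and $\ell>0$, with measure $dx\,dz/\ell$. We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and product, and $\bar f$ for the mean of $f$ in $z$.

The obstacle is any compact set $K\subset X$, possibly empty. Let $H$ and $V$ be the closures, in $L^2(X)$ and $H^1(X)$, of the divergence-free fields in $C_c^\infty(X\setminus K)$. All fields are extended by zero to $K$.

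Let $\mu$ be a finite signed measure on $\mathbb R^2$, and put
$$\alpha=\mu(\mathbb R^2),\qquad b(t)=\Theta_t*\mu .$$
The main case is $\mu=\alpha\delta_0$, where $b=\alpha\Theta$. General $\mu$ allows merely integrable tails of vorticity. Let $U=b-q$, where $q$ is the compactly supported correction of §2.2 that makes $U$ vanish near $K$. If $K=\emptyset$, then $q=0$.

We start at time $1$ from $u(1)=U(1)+v_0$, with $v_0\in H$. Write
$$\mathcal N(\varphi)=-\langle\nabla u,\nabla\varphi\rangle-\langle u\cdot\nabla u,\varphi\rangle .$$

**Definition.** The field $u=U+v$ is a *Leray solution* if $v\in C_w([1,\infty);H)\cap L^2_{\rm loc}([1,\infty);V)$, $v(1)=v_0$, and
$$\big[\langle v,\varphi\rangle\big]_s^t=\int_s^t\mathcal N(\varphi)-\langle\partial_tU,\varphi\rangle+\langle v,\partial_t\varphi\rangle,\tag{1.1}$$
$$\big[\tfrac12\|v\|^2\big]_s^t\le\int_s^t\mathcal N(v)-\langle\partial_tU,v\rangle .\tag{1.2}$$
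Here (1.1) holds for all $1\le s\le t$ and $\varphi\in C^1([s,t];V)$. The strong energy inequality (1.2) holds for $s=1$ and almost every $s>1$, and all $t\ge s$. We call these $s$ *good times*, and we may assume that $v(s)\in V$ at good times $s>1$.

For $K=\emptyset$, Leray's construction gives such a solution, which is moreover suitable in the sense of [CKN]. The usual solutions in a planar exterior domain are Leray solutions independent of $z$. We do not discuss existence for other $K$.

### 1.3. Results

**Theorem 1 (global stability).** For all $K$, $\mu$ and $v_0\in H$, every Leray solution satisfies
$$\sup_{t\ge1}\|u(t)-b(t)\|\le C,\qquad \lim_{t\to\infty}\|u(t)-b(t)\|=0,$$
where $C$ depends only on $K$, $\ell$ and bounds for $|\mu|(\mathbb R^2)$ and $\|v_0\|$.

Thus $\|u(t)-\alpha\Theta_t\|\to0$ when $\mu=\alpha\delta_0$. For general $\mu$ the same convergence holds in $L^{2,\infty}$, since $\|b(t)-\alpha\Theta_t\|_{L^{2,\infty}}\le C\|G_t*\mu-\alpha G_t\|_1\to0$.

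**Theorem 2 (sharp rates).** Let $\mu=\alpha\delta_0$ and $0<\beta<\frac12$. A Leray solution satisfies $\|u(t)-\alpha\Theta_t\|=O(t^{-\beta})$ if and only if $\|e^{t\Delta}\bar v_0\|=O(t^{-\beta})$, where $e^{t\Delta}$ is the heat semigroup of $\mathbb R^2$.

The next statement is the conclusion of [GM, Theorem 1.2], now for every circulation.

**Corollary 3 (exterior domains).** Let $\Omega\subset\mathbb R^2$ be a smooth exterior domain. Let $\chi$ be a smooth radial function that vanishes near $\mathbb R^2\setminus\Omega$ and equals $1$ near infinity. For every $\alpha\in\mathbb R$ and $v_0\in L^2_\sigma(\Omega)$, the no-slip solution with $u(1)=\alpha\chi\Theta_1+v_0$ satisfies
$$\|u(t)-\alpha\Theta_t\|_{L^2(\Omega)}+\sqrt t\,\|\nabla(u(t)-\alpha\Theta_t)\|_{L^2(\Omega)}\to0 .$$
If also $v_0\in L^p$ with $1<p<2$, this quantity is $O(t^{1/2-1/p})$.

**Theorem 4 (the filament with large data).** Let $K=\emptyset$ and $\mu=\alpha\delta_0$.

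(i) Every Leray solution is smooth for large $t$, and $\sqrt t\,\|\nabla(u(t)-\alpha\Theta_t)\|\to0$.

(ii) Suppose also that $u$ is suitable, $e^{|x|^2/8}\operatorname{curl}v_0\in L^2(X)$, and $\alpha\ge\alpha_0$. Then the non-axisymmetric part $\omega_{\ne}$ of the vorticity about some vertical axis satisfies
$$\|\omega_{\neq}(t)\|=O\big(t^{-1/2-\kappa\sqrt\alpha}\big).$$
Here $\alpha_0$ and $\kappa$ are the universal constants of [LZZ].

Let $u^\mu$ denote the solution in $\mathbb R^2$ with initial vorticity $\mu$; see (A) below.

**Theorem 5 (vanishing obstacle).** Let $\Omega$ be a smooth exterior domain and $\mu$ a finite measure. Let $u^\varepsilon$ be the no-slip solution in $\varepsilon\Omega$ with divergence-free data $u_0^\varepsilon$ at time $0$, tangent to the boundary. Suppose that $u^\varepsilon_0-\Theta_{\varepsilon^2}*\mu$ is bounded in $L^2(\mathbb R^2)$ and tends weakly to $0$ as $\varepsilon\to0$. Then $u^\varepsilon\to u^\mu$ in $L^2_{\rm loc}((0,\infty)\times\mathbb R^2)$.

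This covers the data of [ILL], with fixed vorticity $\omega_0$ and any circulation $\gamma$ around the obstacle, on taking $\mu=\omega_0+\gamma\delta_0$. Indeed, the part of these data with zero circulation differs from $\Theta_{\varepsilon^2}*\omega_0$ by $o(1)$ in $L^2$. The harmonic part differs from $\gamma\Theta_{\varepsilon^2}$ by $\varepsilon^{-1}f(x/\varepsilon)$ with a fixed $f\in L^2$.

The proofs use compactness and do not quantify the time needed to reach the asymptotic regime. They do not cover non-periodic perturbations in $\mathbb R^3$.

### 1.4. Quoted results and method

Besides classical Navier–Stokes theory, we use three results.

**(A)** [GG] For every finite measure $\mu$, the planar vorticity equation has a unique solution $\omega\in C((0,\infty);L^1\cap L^\infty)$ that is bounded in $L^1$ and tends weak-$*$ to $\mu$ as $t\to0$. For $\mu=\alpha\delta_0$, its velocity $u^\mu$ is $\alpha\Theta$.

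**(B)** [GW], [GM2, Proposition 2.4] Consider $\partial_t\zeta+\alpha(\Theta\cdot\nabla\zeta+v\cdot\nabla G)=\Delta\zeta$, where $v$ is the Biot–Savart velocity of $\zeta$. Written for $Z(\xi,\tau)=t\zeta(\sqrt t\xi,t)$ with $\tau=\log t$, it generates a semigroup of norm at most $C_\alpha e^{-\tau/2}$ on $\{Z:(1+|\xi|)^3Z\in L^2,\ \int Z=0\}$.

**(C)** [LZZ, Theorem 1.1] Let $\ell=2\pi$ and $\alpha\ge\alpha_0$. Put $\|f\|_*=\sum_k\|e^{|x|^2/8}f_k\|$, where $f_k$ are the Fourier coefficients in $z$. Suppose that $\zeta=\omega(1)-\alpha G_1e_z$ satisfies $\|\zeta\|_*\le\varepsilon(\alpha)$, $\int\zeta_3=0$ and $\int x\zeta_3=0$. Then the strong solution is global and $\|\omega_{\ne}(t)\|=O(t^{-1/2-\kappa\sqrt\alpha})$. We use this only for Theorem 4(ii).

Comparing $u$ with an older vortex is an idea of [GM]. Splitting into low and high frequencies goes back to Schonbek [S]. Rescaling arguments appear in [Ca, IKL], and the removal of a small obstacle by cut-offs in [ILL].

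Two steps are new. The first is a choice of time at which the energy is almost maximal while the preceding dissipation is bounded independently of the energy. This gives a uniform bound (§3). The second shows that this bound on the velocity forces every large-scale limit to have vorticity bounded in $L^1$ (§4). The proof of Theorem 1 never uses the vorticity equation of the actual solution.

## 2. Preliminaries

In §§2–3, constants depend only on $K$, $\ell$ and bounds for $|\mu|(\mathbb R^2)$ and $\|v_0\|$.

### 2.1. Cut-offs

A *planar field* is a field $\varphi=(\varphi_h,\varphi_3):\mathbb R^2\to\mathbb R^3$ with $\operatorname{div}\varphi_h=0$. If it is smooth, write $\varphi_h=\nabla^\perp\psi$ with $\psi(0)=0$.

Fix a smooth $\eta$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. For $\rho\ge4$ put
$$\eta_\rho(x)=\eta\Big(\frac{\log|x|}{\log\rho}\Big),\qquad Q_\rho\varphi=\big(\nabla^\perp(\eta_\rho\psi),\,\eta_\rho\varphi_3\big).$$
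This planar field is supported in the disc $\overline B_\rho$ and equals $\varphi$ on $B_{\sqrt\rho}$. We have $|\nabla^j\eta_\rho|\le C|x|^{-j}/\log\rho$ for $j=1,2$, and $|\psi|\le|x|\,\|\varphi\|_{L^\infty(B_\rho)}$ on $B_\rho$. Hence
$$\|Q_\rho\varphi\|_\infty\le C\|\varphi\|_{L^\infty(B_\rho)},\qquad 
\|\nabla Q_\rho\varphi\|\le C\rho\|\nabla\varphi\|_\infty+\frac{C\|\varphi\|_{L^\infty(B_\rho)}}{\sqrt{\log\rho}}.\tag{2.1}$$

Fix $\rho_0\ge4$ with $K\subset B_{\sqrt{\rho_0}}\times\mathbb T$. Every planar $H^1$ field vanishing on $B_{\sqrt{\rho_0}}$ belongs to $V$. To see this, subtract from its stream function the mean over a large annulus, cut off there, and mollify.

Let $\mathcal D$ be the set of smooth planar fields compactly supported in $\mathbb R^2\setminus\{0\}$. It is dense among planar $H^1$ fields, hence among planar $L^2$ fields. Indeed, for a planar $\varphi\in C_c^\infty$, the field $[Q_\rho\varphi(\cdot/\lambda)](\lambda x)$ equals $\varphi$ near $0$. By (2.1), its $H^1$ norm is $O(\rho/\lambda+(\log\rho)^{-1/2})$.

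### 2.2. The background flow

We have $\partial_tb=\Delta b$. Scaling, Plancherel's theorem and Minkowski's inequality give
$$\|b\|_p\le Ct^{\frac1p-\frac12}\ \ (p>2),\qquad \|\nabla b\|_p\le Ct^{\frac1p-1}\ \ (p>1),\qquad \|b(t)-b(T)\|^2\le C\log\frac Tt\ \ (t\le T).$$
For $2<p\le\infty$, dominated convergence gives, as $t\to\infty$,
$$t^{\frac12-\frac1p}\|b(t)-\alpha\Theta_t\|_p\le\int\|\Theta_1(\cdot-y/\sqrt t)-\Theta_1\|_p\,d|\mu|(y)\to0 .\tag{2.2}$$

If $K\ne\emptyset$, define $q=Q_{\rho_0}b$. By (2.1), $\|q\|_\infty+\|q\|_{H^1}\le Ct^{-1/2}$. Thus $U=b-q$ satisfies, for $1\le t\le T$,
$$\|U\|_\infty+\|U\|_4^2+\|\nabla U\|\le Ct^{-1/2},\qquad \|U(t)-U(T)\|^2\le C_1\Big(1+\log\frac Tt\Big).\tag{2.3}$$

Expanding $u=U+v$, we get for $\varphi\in V$
$$\mathcal N(\varphi)-\langle\partial_tU,\varphi\rangle=\langle U\otimes v+v\otimes U-\nabla v,\nabla\varphi\rangle-\langle v\cdot\nabla v,\varphi\rangle+R(\varphi),\tag{2.4}$$
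where, because $\Theta\cdot\nabla\Theta$ is a gradient,
$$R(\varphi)=\langle\nabla q+U\otimes U-\alpha^2\Theta\otimes\Theta,\nabla\varphi\rangle+\langle\partial_tq,\varphi\rangle .$$
The field $\partial_tq$ is supported in $\overline B_{\rho_0}$, has zero mean, and is $O(t^{-3/2})$. Also $|\Theta_t|\le C/t$ on $B_{\rho_0}$. By (2.1) and Poincaré's inequality, $|R(\varphi)|\le r(t)\|\nabla\varphi\|$ with
$$r(t)=C\big(\|b-\alpha\Theta\|_\infty+t^{-1/4}\|b-\alpha\Theta\|_4+t^{-1}\big).$$
In particular,
$$r\le Ct^{-1/2},\qquad r=o(t^{-1/2}),\qquad r\le C/t\ \text{ if }\mu=\alpha\delta_0 .\tag{2.5}$$

Put
$$E=\|v\|^2,\qquad d=\|\nabla v\|,\qquad g=\big\||U||v|\big\| .$$
From (1.2) and (2.4), for good $s$ and $t\ge s$,
$$E(t)+\int_s^td^2\le E(s)+2\int_s^t(g^2+r^2).\tag{2.6}$$
Since $g^2\le CE/t$, Gronwall's lemma gives $E(t)\le Ct^C$, and
$$E(t)+\int_s^td^2\le C\Big(E(s)+\int_s^tr^2\Big)\qquad(s\text{ good},\ s\le t\le4s).\tag{2.7}$$

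We also apply the planar Ladyzhenskaya inequality to $a(x)=\|v(x,\cdot)\|_{L^2(\mathbb T)}$. It gives $\|a\|_4^2\le C\|v\|d$. Hence, for planar $\varphi$,
$$g\le Ct^{-1/4}(\|v\|d)^{1/2},\qquad 
|\langle v\cdot\nabla v,\varphi\rangle|\le C\min\big\{\|v\|d\,\|\nabla\varphi\|,\ \|v\|^{1/2}d^{3/2}\|\varphi\|_4\big\}.\tag{2.8}$$

### 2.3. Comparison with the heat flow

**Lemma 6.** Let $0<\varepsilon\le1$, $\rho\ge\rho_0$ and $t\ge\rho^3$. Then
$$\big\|e^{\varepsilon t\Delta}\bar v(t)-e^{((1+\varepsilon)t-1)\Delta}\bar v_0\big\|\le C_\varepsilon\mathcal E_\rho(t),\tag{2.9}$$
where $C_\varepsilon$ is independent of $\rho$ and
$$\mathcal E_\rho(t)=\frac\rho{\sqrt t}\sup_{[1,t]}\|v\|+\frac1{\sqrt t}\int_1^t\Big(\frac d{\sqrt{\log\rho}}+g+r\Big)+\int_1^t\min\Big\{\frac{\|v\|d}{t^{1/2}},\frac{\|v\|^{1/2}d^{3/2}}{t^{1/4}}\Big\}.$$
Consequently, if $t$ is good,
$$\|v(t)\|\le\|e^{(t-1)\Delta}\bar v_0\|+(\sqrt{\varepsilon t}+\ell)\,d(t)+C_\varepsilon\mathcal E_\rho(t).\tag{2.10}$$

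*Proof.* Let $f$ be planar with $\|f\|=1$, and put $\phi(s)=e^{((1+\varepsilon)t-s)\Delta}f$ for $1\le s\le t$. For $p\ge2$ we have $\|\nabla^j\phi\|_p\le C_\varepsilon t^{1/p-(j+1)/2}$. By (2.1) and $t\ge\rho^3$,
$$\|Q_\rho\phi\|+t\|Q_\rho\partial_s\phi\|\le C_\varepsilon\rho t^{-1/2},\qquad\|\nabla Q_\rho\phi\|\le C_\varepsilon(t\log\rho)^{-1/2}.$$
The field $\varphi=\phi-Q_\rho\phi$ lies in $C^1([1,t];V)$ and satisfies $\|\nabla\varphi\|+\|\varphi\|_4^2\le C_\varepsilon t^{-1/2}$.

Insert $\varphi$ in (1.1) and use (2.4). The terms $\langle v,\partial_s\phi\rangle-\langle\nabla v,\nabla\phi\rangle$ cancel. The corresponding terms with $Q_\rho\phi$, including the two endpoint terms, are bounded by the last display. The terms containing $U$ and $R$ are at most $(2g+r)\|\nabla\varphi\|$, and the quadratic term is bounded by (2.8). Thus
$$|\langle\bar v(t),\phi(t)\rangle-\langle\bar v_0,\phi(1)\rangle|\le C_\varepsilon\mathcal E_\rho(t).$$
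Since $\bar v$ is planar, (2.9) follows by duality.

For (2.10), use $\|v-\bar v\|\le\ell d$ and $\|\bar v-e^{\sigma\Delta}\bar v\|\le\sqrt\sigma\,d$. ∎

## 3. The uniform energy bound

**Proposition 7.** For all $t\ge1$, we have $E(t)+\int_t^{2t}d^2\le C$.

*Proof.* Suppose that $\|v(t_1)\|=M$ and $\|v\|\le2M$ on $[1,t_1]$. Since $v$ is locally bounded in $L^2$, it suffices to bound $M$; the bound for $d$ then follows from (2.7). Assume that $M$ is large.

*Step 1: an almost decreasing quantity.* Put
$$T=M^2t_1,\qquad w(t)=u(t)-U(T),\qquad h=\|w\|^2 .$$
Then $w=v+W$ with $W=U(t)-U(T)\in C^1([1,T];V)$. Add (1.2), the identity (1.1) with $\varphi=W$, and $[\frac12\|W\|^2]_s^t=\int_s^t\langle\partial_tU,W\rangle$. All terms with $\partial_tU$ cancel, and we obtain $[\frac12h]_s^t\le\int_s^t\mathcal N(w)$ for good $s$. By (2.3),
$$\mathcal N(w)=-\|\nabla w\|^2-\langle\nabla U(T),\nabla w\rangle+\langle(U(T)+w)\cdot\nabla w,U(T)\rangle\le-\tfrac12\|\nabla w\|^2+\frac CT(1+h).$$
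With $A=2C_1$, (2.3) also gives
$$h(t)\le2E(t)+A\Big(1+\log\frac Tt\Big).\tag{3.1}$$
Hence $\int_1^{t_1}(1+h)\le CM^2t_1=CT$, and therefore
$$h(t)+\int_s^t\|\nabla w\|^2\le h(s)+C\qquad(s\text{ good},\ s\le t\le t_1).\tag{3.2}$$
The constant does not depend on $M$.

*Step 2: choice of a time.* Choose $t_2\in[1,t_1]$ at which $h(t)+A\log t$ is within $1$ of its supremum over $[1,t_1]$. Then $h(s)-h(t_2)\le1+A\log(t_2/s)$ for $s\le t_2$. Use (3.2) and $\|\nabla W\|^2\le C/t$ to get
$$\int_s^{t_2}d^2\le C\Big(1+\log\frac{t_2}s\Big)\qquad(1\le s\le t_2).\tag{3.3}$$
This holds first for good $s$, and then for all $s$ by continuity.

The energy at $t_2$ is still large. By (3.1) and the choice of $t_2$,
$$2E(t_2)\ge h(t_1)+A\log\frac{t_1}{t_2}-1-A\Big(1+\log\frac T{t_2}\Big)=h(t_1)-1-A-2A\log M .$$
Moreover $h(t_1)\ge\frac12M^2-C_1(1+2\log M)$. Thus $E(t_2)\ge M^2/5$ for large $M$. Since $E(t)\le Ct^C$, this forces $t_2\ge cM^c$ for some $c>0$.

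By (3.3), there is a good $t\in[t_2/2,t_2]$ with $t\,d(t)^2\le C$. By (2.7), $\|v(t)\|\ge cM$.

*Step 3: conclusion.* By (3.3), the integral of $d^2$ over $[2^{-j-1}t,2^{-j}t]\cap[1,\infty)$ is at most $C(1+j)$. Hölder's inequality and summation over $j$ give
$$t^{-1/2}\int_1^td+t^{-1/4}\int_1^td^{3/2}\le C .$$
By (2.8), $g(s)\le CM^{1/2}(s^{-1/2}+d(s))$. Apply (2.10) with $\varepsilon=1$ and $\rho=\rho_0$, using the second entry of the minimum. We obtain
$$cM\le C+CM^{1/2}+Ct^{-1/2}M .$$
As $t\ge cM^c/2$, this bounds $M$. ∎

## 4. Rigidity of large-scale limits

Let $0\le\beta<\frac12$. Consider a planar field $v(t)$ and a matrix field $F(t)$ on $\mathbb R^2$, for $0<t\le1$. We call the pair *admissible* if
$$\|v(t)\|^2+\int_{t/2}^t\big(\|\nabla v\|^2+\|F\|^2\big)\le Ct^{-2\beta},\tag{4.1}$$
$$v(t)=-\int_0^te^{(t-s)\Delta}P\operatorname{div}F(s)\,ds .\tag{4.2}$$
Here $P$ is the Leray projection, which acts as the identity on the third component. Dyadic summation in (4.1) gives
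$$\int_0^\sigma\big(\|\nabla v\|+\|F\|\big)\le C\sigma^{1/2-\beta}.\tag{4.3}$$

**Proposition 8.** Let $(v,F)$ be admissible.

(a) If $\beta=0$ and $F=u\otimes u$ with $u=\Theta*\mu+v$, then $u=(u^\mu,0)$.

(b) If $F=\alpha(\Theta\otimes v+v\otimes\Theta)$, then $v=0$.

*Proof.* Away from $t=0$, $v$ solves a planar Navier–Stokes or linearized system in the energy class, so it is smooth. Test with $-\Delta v$ and use $\|v\|_\infty^2\le C\|v\|\|\Delta v\|$. For $y=\|\nabla v\|^2$ this gives
$$y'\le C(t^{-1}+y)y+Ct^{-2}\ \text{ in (a)},\qquad y'\le Ct^{-1}y+Ct^{-2-2\beta}\ \text{ in (b)}.$$
Apply Gronwall's lemma from a time in $[t/2,t]$ at which $y\le Ct^{-1-2\beta}$. With (4.1), we get
$$\|\nabla v(t)\|\le Ct^{-1/2-\beta}.\tag{4.4}$$

*(a)* We now have $\|u\|_4\le Ct^{-1/4}$ and $\|\nabla u\|\le Ct^{-1/2}$, so $\|u\cdot\nabla u\|_{4/3}\le Ct^{-3/4}$. Since $P$ is bounded on $L^{4/3}$, (4.2) gives
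$$\|v\|_{4/3}\le Ct^{1/4},\qquad\|\nabla v\|_{4/3}\le Ct^{-1/4}.$$
The second bound holds for $\nabla(\Theta*\mu)$ too. Hence $\|u\cdot\nabla u\|_1\le\|u\|_4\|\nabla u\|_{4/3}\le Ct^{-1/2}$. Taking the curl of (4.2) removes $P$, and so
$$\|\operatorname{curl}v_h(t)\|_1\le C\int_0^t(t-s)^{-1/2}s^{-1/2}\,ds\le C .$$

Thus $\omega=G_t*\mu+\operatorname{curl}v_h$ is bounded in $L^1$. It is continuous in $L^1\cap L^\infty$ for $t>0$, by the same formula and smoothness. Its Biot–Savart velocity is $u_h$, because $u_h\in L^4$. As $t\to0$, we have $v\to0$ in $L^{4/3}$, so $\omega\to\mu$ in distributions and hence weak-$*$. Continuing $\omega$ past $t=1$ and applying (A), we find $u_h=u^\mu$.

Finally, $\partial_tv_3+u_h\cdot\nabla v_3=\Delta v_3$. So $\|v_3\|_{4/3}$ is nonincreasing. It tends to $0$ as $t\to0$, whence $v_3=0$.

*(b)* Fix $p\in(1,2)$ with $\frac1p>\frac12+\beta$. Put $\zeta=\operatorname{curl}v_h$ and $f=\alpha(\Theta\zeta+Gv_h)$. By Hölder's inequality, (4.1) and (4.4),
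$$\|\Theta\cdot\nabla v_3\|_p+\|f\|_p\le Ct^{1/p-3/2-\beta}.$$
This is integrable at $0$. By (4.2), $\|v_3\|_p\to0$ as $t\to0$, and $v_3=0$ as before. Also
$$\zeta(t)=-\int_0^t\operatorname{div}e^{(t-s)\Delta}f(s)\,ds .$$

We claim that
$$\big\||x|^j\zeta(t)\big\|\le C_jt^{(j-1)/2-\beta}\qquad(j=0,1,2,\dots).\tag{4.5}$$
For $j=0$ this is (4.4). Suppose it holds for $j-1$. Since $|x||\Theta|\le C$, we have $\||x|^jf(s)\|\le Cs^{j/2-1-\beta}$. Use $|x|^j\le C(|y|^j+|x-y|^j)$ in the convolution. Young's inequality gives
$$\big\||x|^j\zeta(t)\big\|\le C\int_0^t\Big((t-s)^{-\frac12}s^{\frac j2-1-\beta}+(t-s)^{\frac j2-\frac1p}s^{\frac1p-\frac32-\beta}\Big)ds .$$
Both integrals converge for $j\ge1$, and (4.5) follows.

In particular $\zeta$ is integrable. Being the curl of an $L^2$ field, it has zero integral. So its self-similar profile $Z$ lies in the space of (B), with norm at most $Ce^{-\beta\tau}$. It is continuous in that space by smoothness and (4.5) with $j=4$. By (B), for $\tau'<\tau\le0$, the norm of $Z(\tau)$ is at most $Ce^{-(\tau-\tau')/2}e^{-\beta\tau'}$. Let $\tau'\to-\infty$. Since $\beta<\frac12$, we get $Z=0$, and hence $v_h=0$. ∎

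**Lemma 9 (compactness).** Let $v_n$ be planar fields and $F_n$ matrix fields satisfying (4.1) uniformly. Suppose that, for every $\varphi\in\mathcal D$ and $t\in(0,1]$,
$$\langle v_n(t),\varphi\rangle-\int_0^t\langle F_n-\nabla v_n,\nabla\varphi\rangle\to0 .$$
Then there are a subsequence and an admissible pair $(v,F)$ such that, for all $\sigma\in(0,1)$ and $L>0$, $v_n\to v$ in $L^2((\sigma,1)\times B_L)$ and $F_n\rightharpoonup F$ in $L^2((\sigma,1)\times\mathbb R^2)$.

*Proof.* Extract a subsequence along which $F_n$ and $\nabla v_n$ converge weakly on each $(\sigma,1)\times\mathbb R^2$. By (4.3), the integrals from $0$ to $t$ converge. By density of $\mathcal D$, $v_n(t)$ has a weak $L^2$ limit $v(t)$ for every $t$.

In particular $v_n(t)\to v(t)$ in $H^{-1}(B_L)$. Dominated convergence and the inequality $\|f\|_{L^2(B_L)}\le\varepsilon\|f\|_{H^1(B_L)}+C_\varepsilon\|f\|_{H^{-1}(B_L)}$ give the strong convergence.

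The limit satisfies $\langle v(t),\varphi\rangle=\int_0^t\langle F-\nabla v,\nabla\varphi\rangle$ for $\varphi\in\mathcal D$. By density and (4.3), this holds for all planar $\varphi\in H^1$. Thus $v(t)=\int_0^t(\Delta v-P\operatorname{div}F)$ in $H^{-1}$, which implies (4.2). ∎

## 5. Proofs of Theorems 1 and 2

Return to a Leray solution. Put $v_\lambda(x,t)=\lambda\bar v(\lambda x,\lambda^2t)$, extended by zero for $t<\lambda^{-2}$. Define $b_\lambda$ and $U_\lambda$ by the same scaling.

For $\varphi\in\mathcal D$, use $\varphi^\lambda=\lambda^{-1}\varphi(\cdot/\lambda)$ in (1.1). For large $\lambda$ it is supported where $U=b$. Since $\partial_tb=\Delta b$, we obtain for $\lambda^{-2}\le t\le1$
$$\langle v_\lambda(t),\varphi\rangle=\langle\bar v_0,\varphi^\lambda\rangle+\int_{\lambda^{-2}}^t\big\langle(b_\lambda+v_\lambda)\otimes(b_\lambda+v_\lambda)-\nabla v_\lambda,\nabla\varphi\big\rangle+O\Big(\frac{\log\lambda}{\lambda^2}\Big).\tag{5.1}$$
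The error comes from $(v-\bar v)\otimes(v-\bar v)$. It is at most $\ell^2\|\nabla\varphi^\lambda\|_\infty\int_1^{\lambda^2}d^2$, which has the stated size by Proposition 7.

**Lemma 10.** Let $t_n\to\infty$, and assume one of the following.

(a) $\beta=0$ and $\delta_n=1$.

(b) $\mu=\alpha\delta_0$, $0<\beta<\frac12$ and $\|e^{t\Delta}\bar v_0\|=O(t^{-\beta})$. The positive numbers $\delta_n$ satisfy $\delta_n\to0$, $\delta_nt_n^\beta\to\infty$, and $\|v(s)\|\le2\delta_n(s/t_n)^{-\beta}$ on $[1,t_n]$.

Then
$$E(s)+\int_{\max(1,s/2)}^sd^2\le C\delta_n^2(s/t_n)^{-2\beta}\qquad(1\le s\le t_n),\tag{5.2}$$
and, for every $\sigma\in(0,1)$,
$$\int_{\sigma t_n}^{t_n}g^2=o(\delta_n^2).\tag{5.3}$$

*Proof.* In case (a), (5.2) is Proposition 7. In case (b), it follows from (2.7) and $r\le C/t$.

Let $\lambda=\sqrt{t_n}$ and $v_n=v_\lambda/\delta_n$. For $t\ge1/t_n$ define
$$F_n=(b_\lambda+v_n)\otimes(b_\lambda+v_n)\ \text{ in (a)},\qquad F_n=\alpha(\Theta\otimes v_n+v_n\otimes\Theta)+\delta_nv_n\otimes v_n\ \text{ in (b)},$$
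and put $F_n=0$ for earlier times. The uniform bound (4.1) follows from (5.2), Ladyzhenskaya's inequality and $\delta_n\|v_n\|\le C$.

We check that $\langle\bar v_0,\varphi^\lambda\rangle=o(\delta_n)$. In case (a), $\varphi^\lambda\rightharpoonup0$ in $L^2$. In case (b), the Fourier transform of $\bar v_0$ has $L^2$ norm at most $Ck^{2\beta}$ on $\{|\xi|\le k\}$, for all $k>0$. Sum over the disc $|\xi|\le1/\lambda$ and the annuli $|\xi|\sim2^j/\lambda$, using the rapid decay of $\hat\varphi$. This gives $|\langle\bar v_0,\varphi^\lambda\rangle|\le C_\varphi t_n^{-\beta}=o(\delta_n)$.

Divide (5.1) by $\delta_n$. In case (b), the term $\Theta\otimes\Theta$ drops out. Lemma 9 applies. By (2.2) and the strong local convergence, every limit satisfies the hypotheses of Proposition 8(a) with the measure $\alpha\delta_0$, or those of Proposition 8(b). Every limit therefore vanishes, so $v_n\to0$ in $L^2((\sigma,1)\times B_L)$ for all $L$.

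By Poincaré's inequality in $z$ and (5.2),
$$\delta_n^{-2}\int_{\sigma t_n}^{t_n}g^2\le\int_\sigma^1\big\||U_\lambda||v_n|\big\|^2dt+\frac{C_\sigma}{t_n}.$$
For $\sigma\le t\le1$,
$$\big\||U_\lambda||v_n|\big\|\le\|U_\lambda-\alpha\Theta\|_4\|v_n\|_4+C_\sigma\|v_n\|_{L^2(B_L)}+CL^{-1}\|v_n\| .$$
By (2.2) and the bounds on $q$, $U_\lambda\to\alpha\Theta$ in $L^4$, uniformly on $[\sigma,1]$. Letting $n\to\infty$ and then $L\to\infty$ proves (5.3). ∎

**Proof of Theorem 1.** We have $u-b=v-q$ and $\|q\|\le Ct^{-1/2}$. In view of Proposition 7, it remains to show that $E_*=\limsup_{t\to\infty}E(t)$ is zero.

Choose $t_n\to\infty$ with $E(t_n)\to E_*$. For $\sigma\in(0,\frac12)$, choose good times $s_n\in[\sigma t_n/2,\sigma t_n]$. By (2.5), (2.6) and Lemma 10(a),
$$\int_{\sigma t_n}^{t_n}d^2\le E(s_n)-E(t_n)+o(1).$$
Since $\limsup E(s_n)\le E_*$, the left side tends to $0$. In particular, there are good times $t_n'\in[t_n/2,t_n]$ with $t_n'd(t_n')^2\to0$.

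Consider $\mathcal E_{\rho_0}(t_n')$, using the first entry of the minimum. The first term and the integral of $r$ tend to $0$. In the other integrals, the interval $[1,\sigma t_n]$ contributes at most $C\sqrt\sigma$, by (5.2) and $g\le Cs^{-1/2}$. The rest contributes $o(1)$, by the Cauchy–Schwarz inequality. As $\sigma$ is arbitrary, $\mathcal E_{\rho_0}(t_n')\to0$.

Since $\|e^{t\Delta}\bar v_0\|\to0$, (2.10) gives $E(t_n')\to0$. Then (2.7) gives $E(t_n)\to0$, so $E_*=0$. ∎

**Proof of Theorem 2.** Suppose that $\|e^{t\Delta}\bar v_0\|=O(t^{-\beta})$ but $t^\beta\|v(t)\|$ is unbounded. Choose $t_n\to\infty$ so that $t_n^\beta\|v(t_n)\|$ tends to infinity and is at least half the supremum of $t^\beta\|v(t)\|$ over $[1,t_n]$. Put $\delta_n=\|v(t_n)\|$. By Theorem 1, $\delta_n\to0$, so Lemma 10(b) applies.

By (5.2), there are good times $t_n'\in[t_n/2,t_n]$ with $t_n'd(t_n')^2\le C\delta_n^2$. By (2.7) and $1/t_n=o(\delta_n^2)$, we have $\|v(t_n')\|\ge c\delta_n$.

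Fix $\rho$, and estimate the terms of $\mathcal E_\rho(t_n')$.

- The first term and the integral of $r$ are $O(t_n^{-1/2}\log t_n)=o(\delta_n)$.
- By (5.2), the term with $d/\sqrt{\log\rho}$ is at most $C\delta_n/\sqrt{\log\rho}$.
- In $t_n^{-1/2}\int_1^{t_n}(g+\|v\|d)$, the interval $[1,\sigma t_n]$ contributes at most $C\sigma^{1/2-\beta}\delta_n$. The rest contributes $o(\delta_n)$, by (5.2), (5.3) and $\delta_n\to0$. So this integral is $o(\delta_n)$.

Divide (2.10) by $\delta_n$ and let $n\to\infty$. We obtain
$$c\le C\sqrt\varepsilon+C_\varepsilon(\log\rho)^{-1/2}.$$
Taking $\varepsilon$ small and then $\rho$ large gives a contradiction.

Conversely, let $\|v(t)\|=O(t^{-\beta})$. Then (2.7) gives $\int_t^{2t}d^2=O(t^{-2\beta})$, and so $\mathcal E_{\rho_0}(t)=O(t^{-\beta})$. By (2.9) with $\varepsilon=1$, $\|e^{(2t-1)\Delta}\bar v_0\|=O(t^{-\beta})$. ∎

## 6. Exterior domains

**Proof of Corollary 3.** Take $K=(\mathbb R^2\setminus\Omega)\times\mathbb T$ and $\mu=\alpha\delta_0$. The field $\alpha\chi\Theta-U$ is smooth, divergence-free and compactly supported in $\Omega$. So the solution of [GM] is a Leray solution, and $v=u-U$ is continuous in $H^1$ for $t>1$. Theorems 1 and 2 give the $L^2$ statements.

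For the gradient, let $S$ be the Stokes semigroup and $P_\Omega$ the Leray projection in $\Omega$. We use $\|\nabla S(t)f\|\le\|\nabla f\|$ and, from [GM, Proposition 3.1],
$$\|\nabla S(t)P_\Omega f\|\le Ct^{-1/p}\|f\|_p\qquad(1<p\le2).$$
Here $U\cdot\nabla U$ is a gradient, so $R$ is the field $\partial_tq-\Delta q$. It is supported in $\overline B_{\rho_0}$ and is $O(1/t)$. Let $p$ be the exponent in the statement, or $4/3$ if none is given.

For large $\tau$, put $y=\sqrt\tau\,d$ and $m_\tau=\sup_{[\tau/2,4\tau]}\|v\|+\tau^{1/2-1/p}$. By (2.7), there is $s\in[\tau,2\tau]$ with $y(s)\le Cm_\tau$. On $[s,4\tau]$, as long as $y\le1$, Ladyzhenskaya's inequality gives
$$\|u\cdot\nabla v+v\cdot\nabla U\|_{4/3}\le C\tau^{-3/4}(y+m_\tau).$$
Duhamel's formula then yields
$$y(t)\le Cm_\tau+C\tau^{-1/4}\int_s^t(t-s')^{-3/4}y(s')\,ds'.$$
The singular Gronwall lemma, in the variable $t/\tau$, gives $y\le Cm_\tau$. Since $m_\tau\to0$, the condition $y\le1$ persists on $[s,4\tau]\supset[2\tau,4\tau]$. Finally, $\|\nabla q\|\le C/t$. ∎

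**Proof of Theorem 5.** Let $\mu_\varepsilon$ be the image of $\mu$ under $x\mapsto x/\varepsilon$. The field $\varepsilon u^\varepsilon(\varepsilon x,\varepsilon^2(t-1))$ is a Leray solution in the fixed domain $\Omega$, with measure $\mu_\varepsilon$. The total variation of $\mu_\varepsilon$ and the norm of the initial perturbation are bounded uniformly in $\varepsilon$. Hence Proposition 7 and (5.1) hold uniformly.

Take $\lambda=1/\varepsilon$. Then $b_\lambda=\Theta*\mu$, and
$$\|b_\lambda(t)+v_\lambda(t)-u^\varepsilon(t-\varepsilon^2)\|\le C\varepsilon/\sqrt t .$$
For small $\varepsilon$, the initial term in (5.1) equals $\langle u_0^\varepsilon-\Theta_{\varepsilon^2}*\mu,\varphi\rangle$, which tends to $0$. Lemma 9 and Proposition 8(a) show that $b_\lambda+v_\lambda\to u^\mu$ in $L^2((\sigma,1)\times B_L)$.

The same argument works on any interval $(0,T]$. The time shift $\varepsilon^2$ does not affect the limit, because translations are continuous in $L^2_{\rm loc}$. ∎

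## 7. Proof of Theorem 4

Here $U=\alpha\Theta$ and $R=0$.

**Part (i).** Agmon's inequality for $\bar v$, and the Sobolev and Poincaré inequalities for $v-\bar v$, give
$$\|v\|_\infty^2\le C\big(\|v\|\|\Delta v\|+\|\Delta v\|^2\big).$$
For a strong solution, $y=d^2$ satisfies $y'+\|\Delta v\|^2\le\|u\cdot\nabla v+\alpha v\cdot\nabla\Theta\|^2$. Since $E$ is bounded, as long as $y$ is below a small constant we get
$$y'+\tfrac12\|\Delta v\|^2\le C(t^{-1}+y)y+Ct^{-2}E .\tag{7.1}$$

By Theorem 1 and (2.7), there is a good $s\in[\tau,2\tau]$ with $sy(s)=o(1)$ as $\tau\to\infty$. By weak–strong uniqueness, $v$ coincides with the strong solution starting from $v(s)\in H^1$. As $\int_s^{4\tau}y\le C$, Gronwall's lemma gives $ty(t)=o(1)$ and prevents blow-up on $[s,4\tau]$. This proves (i).

Integrating (7.1) also gives $\int_t^{2t}\|\Delta v\|^2=o(1/t)$. Fix $T_0$ such that $u$ is smooth on $[T_0,\infty)$ and
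$$\int_t^{2t}\|u\|_\infty^2\le C\qquad(t\ge T_0).\tag{7.2}$$

**Part (ii).** We show that the solution eventually satisfies the hypotheses of (C).

*Step 1: a weighted inequality.* The field $\zeta=\operatorname{curl}v$ solves
$$\partial_t\zeta-\Delta\zeta=\partial_j(\zeta_ju-u_j\zeta)+f,\qquad f=\alpha\big(G\partial_zv-(v\cdot\nabla G)e_z\big).$$
Put $\varpi=e^{|x|^2/4t}$, $k=|\nabla\log\varpi|$, $m=2\|u\|_\infty$ and $Y=\int\varpi|\zeta|^2$. Then $\partial_t\varpi=-k^2\varpi$ and $\int\varpi|f|^2\le C(t^{-2}d^2+t^{-3}E)$. Testing with $2\varpi\zeta$ gives
$$Y'+\int\varpi\big(2|\nabla\zeta|^2+k^2|\zeta|^2\big)\le2\int\varpi|\zeta|\big(k|\nabla\zeta|+m|\nabla\zeta|+mk|\zeta|+|f|\big).$$
Use $2k|\zeta||\nabla\zeta|\le\frac32|\nabla\zeta|^2+\frac23k^2|\zeta|^2$, and Young's inequality for the other terms. We obtain
$$Y'+\frac14\int\varpi\big(|\nabla\zeta|^2+k^2|\zeta|^2\big)\le\Big(16m^2+\frac1t\Big)Y+t\int\varpi|f|^2 .\tag{7.3}$$
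The same computation holds for the bounded weights $\min(\varpi,N)$. Letting $N\to\infty$ justifies it, and shows that finiteness of $Y$ propagates as long as $m$ is square integrable in time.

*Step 2: $Y(T_0)$ is finite.* We have $v_0\in H^1$ and $Y(1)<\infty$. So $u$ is strong up to some $t_0\in(1,T_0)$, and $Y(t_0)<\infty$.

On $[1,T_0+1]\times X$ we have $v\in L^3$, and the pressure of the perturbation lies in $L^{3/2}+L^2$. The Oseen velocity and pressure tend to zero as $|x|\to\infty$. The $\varepsilon$-regularity theorem [CKN] therefore gives $L$ such that $u$ is bounded for $|x|\ge L$ and $t$ in a neighbourhood of $[t_0,T_0]$. By interior regularity, $\zeta$ and $\nabla\zeta$ are locally bounded there.

Multiply $\zeta$ by a cut-off that vanishes for $|x|\le L+1$ and equals $1$ for $|x|\ge L+2$. The product solves an equation of the same form, with bounded velocity and an additional bounded, compactly supported source. Step 1 shows that its weighted norm is finite at $T_0$. Since $\zeta(T_0)\in L^2$, we have $Y(T_0)<\infty$.

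*Step 3: $tY\to0$.* Let $\Lambda>0$. Where $|x|^2\ge16\Lambda t$ we have $k^2/4\ge\Lambda/t$, and elsewhere $\varpi\le e^{4\Lambda}$. Also $\|\zeta\|^2=d^2=o(1/t)$. By (7.3), $J=tY$ satisfies
$$J'\le\Big(16m^2+\frac{2-\Lambda}t\Big)J+o(1/t).$$
By (7.2), for large $\Lambda$ this gives $J(2t)\le\frac12J(t)+o(1)$ and $\sup_{[t,2t]}J\le CJ(t)+o(1)$. Hence $J\to0$. Integrating (7.3) over $[t,2t]$, we find times $t_n\to\infty$ with
$$t_n\int\varpi\big(|\zeta|^2+|\partial_z\zeta|^2\big)\Big|_{t=t_n}\to0 .\tag{7.4}$$

*Step 4: application of (C).* We have $\int\zeta_3(t_n)=0$, since $\bar\zeta_3$ is the integrable curl of an $L^2$ field. Put $a_n=\alpha^{-1}\int x\zeta_3(t_n)$. Then $|a_n|\le Ct_nY(t_n)^{1/2}=o(\sqrt{t_n})$.

Fix a small $\gamma>0$. Choose $\lambda_n\in\frac\ell{2\pi}\mathbb N$ with $\lambda_n^2/t_n\to1+\gamma$. The solution
$$\lambda_nu\big(a_n+\lambda_nx,\ \lambda_nz,\ t_n+\lambda_n^2(t-1)\big)$$
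is $2\pi$-periodic in $z$. At $t=1$, its vorticity minus $\alpha G_1e_z$ is
$$\alpha\big(G_{t_n/\lambda_n^2}(x+a_n/\lambda_n)-G_1(x)\big)e_z+\lambda_n^2\zeta(a_n+\lambda_nx,\lambda_nz,t_n).$$
By the choice of $a_n$, the third component has zero mass and zero first moments.

The first term has $\|\cdot\|_*$ norm $O(\gamma)+o(1)$. For large $n$ we have $|x-a_n|^2/\lambda_n^2\le|x|^2/t_n+1$, and the rescaling in $z$ only relabels Fourier coefficients. The Cauchy–Schwarz inequality in the Fourier index and (7.4) therefore show that the second term has $\|\cdot\|_*$ norm $o(1)$.

For small $\gamma$ and large $n$, (C) applies. By uniqueness of strong solutions, the solution it provides is ours. Undoing the scaling proves (ii), with axis $x=a_n$. ∎
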